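\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\Pf}{\noindent\emph{Proof. }}
\newcommand{\fin}{$\quad_{\blacksquare}$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{On the semipositivity of anticanonical bundles\\ without arithmetical conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the question of Demailly, Peternell and Schneider on the blow-up of the projective plane at nine points of a smooth cubic. We show that this surface carries a K\"ahler metric with semipositive Ricci curvature for every position of the points. The reason is that, in any dimension, a smooth compact K\"ahler anticanonical divisor with flat normal bundle is a leaf of a holomorphic foliation with linear unitary holonomy, with no arithmetical hypothesis. We prove the same for cycles of rational curves, and we deduce the complete list of compact K\"ahler surfaces with semipositive Ricci curvature.
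\end{abstract}

\section{Introduction}

By the theorem of S.-T.~Yau \cite{Yau}, a compact K\"ahler manifold $X$ has a K\"ahler metric with semipositive Ricci curvature if and only if $-K_X$ is \emph{semipositive}, that is, has a smooth Hermitian metric with semipositive curvature. This property lies between two algebraic ones: semiample bundles are semipositive, and semipositive bundles are nef. J.-P.~Demailly, T.~Peternell and M.~Schneider \cite{DPS94} found a ruled surface on which $-K_X$ is nef but not semipositive. They asked what happens for the blow-up of $\PP^2$ at nine points (see \cite{DPS96,Dem}).

Suppose that the nine points lie on a smooth cubic. Its strict transform $Y$ is an anticanonical curve whose normal bundle $N$ has degree zero, and every element of $\mathrm{Pic}^0(Y)$ occurs as $N$. If $N$ is torsion, then $X$ is an elliptic surface and $-K_X$ is semiample. Otherwise the study of a neighborhood of $Y$ meets small divisors, namely the distances from the powers of $N$ to the trivial bundle. Under a diophantine condition these were controlled by V.~Arnold \cite{Arn} and T.~Ueda \cite{Ued}, and M.~Brunella \cite{Bru} deduced that $-K_X$ is then semipositive. X.~Gong and L.~Stolovitch \cite{GS} have linearization theorems under conditions of Brjuno type. T.~Koike treated singular cubics \cite{Koi17,Koi19} and examples of higher dimension \cite{Koi20}, again with a diophantine hypothesis in the positive results. Conditions of this kind leave out a residual subset of $\mathrm{Pic}^0(Y)$, on which, as far as we know, the question has remained open.\\

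In this work we show that no condition is needed: \emph{$-K_X$ is semipositive for every choice of the nine points on the smooth cubic}. We obtain this from a local theorem, valid in every dimension. If a smooth compact K\"ahler hypersurface $Y$ has flat normal bundle and is the polar divisor of a meromorphic volume form, then $Y$ has local equations which differ by constants of modulus one. We also prove this for cycles of rational curves. These two cases complete the classification of compact K\"ahler surfaces with semipositive Ricci curvature. A version with parameters applies to the blow-up of $\PP^3$ at eight points.\\

Our method has some resemblance to the work of M.~Ponce \cite{Pon} on fibered holomorphic maps $(\theta,z)\mapsto(\theta+\alpha,f_\theta(z))$, where an invariant curve with prescribed fibered rotation number is shown to persist under a Brjuno condition. Each stage of that proof solves one cohomological equation many times on a fixed domain. The errors decrease geometrically as long as the perturbation, multiplied by the worst divisor, is small. A complex parameter is corrected in order to keep the rotation number fixed, and the resulting curve depends holomorphically on any further parameter.

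A neighborhood of $Y$ is also fibered by holomorphic discs. The leaves that we look for play the role of the invariant curves, and the monodromy of $N$ plays the role of the fibered rotation number. The new point is that the volume form puts the invariance equation in divergence form. The small divisors then enter only through quotients of modulus one. Thus the iteration on a fixed domain never has to be interrupted, and the arithmetical condition disappears.

Some other ingredients are classical. The operator that we use is the Beurling transform of the Ahlfors--Bers theory \cite{AB}. On a K\"ahler manifold it appears in the Tian--Todorov theorem on deformations of Calabi--Yau manifolds, and its $L^2$ bound was exploited by K.~Liu, S.~Rao and X.~Yang \cite{LRY}. The use of area preservation to cancel a translation term goes back to H.~R\"ussmann \cite{Rus}. Foliations by holomorphic curves were constructed with KAM methods, under a diophantine condition, by J.~Moser \cite{Mos}.

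Let us point out that the volume form and the order of its pole are both essential. Ueda's examples \cite{Ued} show that the local theorem fails for general surfaces, and the ruled surface of \cite{DPS94} shows that it fails for a double pole.

\section{Small divisors and linearized equation}\label{lin}

A line bundle is \emph{unitary flat} if it has local holomorphic frames whose transition functions are constants of modulus one. We call them \emph{flat frames}. On a compact K\"ahler manifold, a line bundle is unitary flat if and only if its real first Chern class vanishes.

\subsection{The case of an elliptic curve}

Let $Y=\C/\Lambda$, with coordinate $\xi$. The sections of a unitary flat bundle $F$ expand in characters $\chi_\kappa(\xi)=\exp\big(i(\kappa\bar\xi+\bar\kappa\xi)\big)$, where $\kappa$ runs through a translate of a lattice. One has
\[
\partial_{\bar\xi}\chi_\kappa=i\kappa\chi_\kappa,\qquad \partial_{\xi}\chi_\kappa=i\bar\kappa\chi_\kappa .
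\]
To solve $\partial_{\bar\xi}u=b$ one divides by $\kappa$, which can be arbitrarily small when $F$ runs through the powers of a given bundle. To solve $\partial_{\bar\xi}u=\partial_\xi b$ one only multiplies by $\bar\kappa/\kappa$. We now give the general form of this remark.

\subsection{The cohomological equation}

Let $Y$ be a compact K\"ahler manifold of dimension $n\geq1$, and let $F$ be a unitary flat line bundle on $Y$. The operators $d=\partial+\db$ act on $F$-valued forms through the flat frames. The K\"ahler identities give $\Delta:=\Delta_{\db}=\Delta_\partial=\frac12\Delta_d$. This Laplacian and its Green operator $G$ commute with $\partial$, $\db$ and their adjoints. We put
\[
T=\db^*G\,\partial .
\]
This operator sends smooth $(n-1,1)$-forms to smooth $(n,0)$-forms and commutes with $\Delta$.

\begin{prop}\label{coh}
For every unitary flat line bundle $F$ the following holds:
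\begin{enumerate}
\item $\|T\phi\|_{L^2}\leq\|\phi\|_{L^2}$.
\item Let $\gamma$ be a smooth $F$-valued $n$-form with $\gamma^{n,0}=-T\gamma^{n-1,1}$. If $d\gamma$ is of pure type $(n,1)$, then $d\gamma=0$.
\end{enumerate}
\end{prop}

\Pf Since $\db\db^*\leq\Delta$, and since $\partial^*\partial G$ is an orthogonal projection,
\[
\|T\phi\|^2_{L^2}=\langle\db\db^*G\partial\phi,G\partial\phi\rangle\leq\langle\partial\phi,G\partial\phi\rangle=\langle\partial^*\partial G\phi,\phi\rangle\leq\|\phi\|_{L^2}^2 .
\]
For the second point put $\phi=\gamma^{n-1,1}$. Then $d\gamma=\db\gamma^{n,0}+\partial\phi=\partial\phi-\db\db^*G\partial\phi$, so that
\[
\db^*d\gamma=\db^*\partial\phi-\Delta G\,\db^*\partial\phi=0 .
\]
The form $d\gamma$ is closed and of pure type, hence $\db$-closed. It is therefore harmonic. Being exact, it is zero.\fin

\subsection{Uniform norms}

Fix an integer $k$ with $2k>n+2$. For a form $\phi$ with values in $F$ we put $\|\phi\|=C_0\|(1+\Delta)^k\phi\|_{L^2}$.

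\begin{lema}\label{norms}
The constant $C_0$ can be chosen so that the following holds for all unitary flat line bundles $F,F'$, with constants that do not depend on them:
\begin{enumerate}
\item $\|T\phi\|\leq\|\phi\|$.
\item The $C^2$ norm of $\phi$ is at most $\|\phi\|$.
\item $\|f\phi\|\leq\|f\|\,\|\phi\|$ for a section $f$ of $F'$ and an $F$-valued form $\phi$.
\item A fixed smooth linear map between bundles of forms is bounded for this norm.
\end{enumerate}
\end{lema}

\Pf The first point follows from Proposition \ref{coh}, since $T$ commutes with $\Delta$. Cover $Y$ by finitely many balls $U_a$, each relatively compact in a larger coordinate ball. On these balls $F$ has flat frames, and in a flat frame the expression of $\Delta$ does not depend on $F$. We also have $\|\phi\|_{L^2}\leq\|(1+\Delta)^k\phi\|_{L^2}$. The interior elliptic estimate thus shows that $\|(1+\Delta)^k\phi\|_{L^2}$ is equivalent to $\sum_a\|\phi\|_{H^{2k}(U_a)}$, uniformly in $F$. The remaining points follow from the Sobolev embedding and product theorems on the balls, if $C_0$ is large.\fin

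\section{Definitions and normal forms}\label{forms}

\begin{defi}
A line bundle on a complex manifold $X$ is \emph{flat near} a compact set if it has a Hermitian metric of zero curvature on some neighborhood of that set. A reduced compact hypersurface $Y\subset X$ is \emph{locally anticanonical} if some neighborhood of $Y$ carries a meromorphic form $\Omega$ of top degree whose divisor is $-Y$.
\end{defi}

The bundle $\OO(Y)$ is flat near $Y$ exactly when $Y$ has local equations $w_a$ whose quotients $w_a/w_b$ are locally constant and of modulus one. The level sets of the $w_a$ then form a foliation with linear unitary holonomy. The \emph{normal bundle} of $Y$ is $N=\OO(Y)|_Y$.

A \emph{cycle} is a connected compact curve $D$ with only nodes as singularities, whose normalization is a union of copies of $\PP^1$, each containing exactly two preimages of nodes. A line bundle of degree zero on every component of $D$ is obtained by gluing trivial bundles at the nodes. The product $\lambda\in\C^*$ of the gluing constants is its \emph{monodromy}, and the bundle is unitary flat if and only if $|\lambda|=1$.

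\subsection{Normal form along a smooth hypersurface}

\begin{lema}\label{discs}
Let $Y$ be a compact complex submanifold of $X$. There is a smooth diffeomorphism $\Phi$ from a neighborhood of the zero section of the normal bundle onto a neighborhood of $Y$, which is the identity on $Y$, is holomorphic on each fiber, and induces the identity on the normal bundle.
\end{lema}

\Pf In a holomorphic chart $(\xi,s)$ where $Y=\{s=0\}$, a local solution sends the normal vector $v$ at $y$ to $(\xi(y),ds(v))$. In such a chart the required properties along $Y$, and the holomorphy on the fibers, are stable under convex combinations whose weights depend only on $y$.

Suppose that a solution $\Phi$ is defined over an open neighborhood $W\subset Y$ of a compact set $K$. Let $\Phi'$ be the local solution over a chart domain $W'\subset Y$, and let $K'\subset W'$ be compact. Take a smooth function $\chi$ on $Y$, with values in $[0,1]$, equal to $0$ near $K\setminus W'$ and to $1$ near $K'\setminus W$. Then $(1-\chi)\Phi+\chi\Phi'$ defines a solution over a neighborhood of $K\cup K'$, on smaller fibers. Finitely many such steps cover $Y$. The resulting map is a diffeomorphism near the zero section by the inverse function theorem.\fin

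Let now $Y$ be a smooth locally anticanonical hypersurface of dimension $n$, with $N$ unitary flat. We write $(y,z)$ for a point of $N$, where $z$ is the coordinate in a flat frame. The form $dz/z$ is globally defined. We call \emph{horizontal} a smooth form
\[
\phi=\sum_{j\geq0}\phi_j(y)z^j ,
\]
where $\phi_j$ is a form on $Y$ with values in $N^{-j}$. If $d_Y$ denotes the differential acting on the coefficients, then $d\phi=d_Y\phi+\frac{dz}z\wedge z\partial_z\phi$. Let $\Omega_Y$ be the residue of $\Omega$. It is a holomorphic $n$-form on $Y$ without zeros.

\begin{prop}\label{nf}
There is a horizontal $n$-form $\beta=\sum_{j\geq1}\beta_jz^j$ such that
\begin{equation}\label{div}
\Phi^*\Omega=\frac{dz}z\wedge\Omega_Y+d\beta .
\end{equation}
If $Y$ is K\"ahler, then $\|\beta_j\|\leq C_1R^{-j}$ for some positive constants $C_1,R$.
\end{prop}

\Pf Near a point of $Y$ choose holomorphic coordinates with $\Omega=\frac{ds}s\wedge d\xi_1\wedge\dots\wedge d\xi_n$. This is obtained from any adapted chart by replacing $\xi_1$ with a primitive of the density. The functions $\xi_i\circ\Phi$, which we still denote by $\xi_i$, are smooth and holomorphic in $z$. Moreover $s\circ\Phi=ze^{\ell}$, where $\ell$ is smooth and holomorphic in $z$. The function $e^{\ell(y,0)}$ is the value of $ds$ on the flat frame, so $\ell(y,0)$ is holomorphic in $y$. We have
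\begin{equation}\label{dec}
\Phi^*\Omega=\Big(\frac{dz}z+d\ell\Big)\wedge d\xi_1\wedge\dots\wedge d\xi_n=\frac{dz}z\wedge P+Q ,
\end{equation}
with $P,Q$ horizontal. The last decomposition is unique, hence global. At $z=0$ we find $P_0=\Omega_Y$ and $Q_0=d_Y\ell(\cdot,0)\wedge\Omega_Y=0$. Since $\Omega$ is closed, $z\partial_zQ=d_YP$, that is, $jQ_j=d_YP_j$. Therefore $\beta=\sum_{j\geq1}P_jz^j/j$ satisfies (\ref{div}). The bound follows from the Cauchy formula in $z$, applied to the derivatives of $P$ in $y$.\fin

\subsection{Normal form along a cycle}

Let $D$ be a locally anticanonical cycle in a surface, with components $D_p$, $p\in\Z/q\Z$, where $q\geq3$. Assume that its normal bundle is unitary flat. Choose a coordinate $\zeta_p$ on $D_p$ equal to $0$ at $D_{p-1}\cap D_p$ and to $\infty$ at $D_p\cap D_{p+1}$. The $p$-th \emph{cross} is the compact set $\{|\zeta_p|\leq2\}\cup\{|\zeta_{p-1}|\geq\frac12\}$.

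\begin{prop}\label{charts}
After multiplying $\Omega$ by a constant, there are holomorphic coordinates $(x_p,y_p)$ near the $p$-th cross with the following properties, where $z_p=x_py_p$:
\begin{enumerate}
\item $(x_p,y_p)=(\zeta_p,0)$ on $D_p$, and $(x_p,y_p)=(0,1/\zeta_{p-1})$ on $D_{p-1}$.
\item $\Omega=\frac{dz_p}{z_p}\wedge\frac{dx_p}{x_p}=-\frac{dz_p}{z_p}\wedge\frac{dy_p}{y_p}$.
\item Near the annulus $\{\frac12\leq|\zeta_p|\leq2\}$ one has
\begin{equation}\label{glue}
y_{p+1}=x_p^{-1}e^{A_p(x_p,z_p)},\qquad z_{p+1}=\lambda_pz_pe^{B_p(x_p,z_p)} .
\end{equation}
Here $A_p,B_p$ are holomorphic and vanish for $z_p=0$, and the constants $\lambda_p$ satisfy $|\lambda_1\cdots\lambda_q|=1$.
\end{enumerate}
\end{prop}

\Pf A slightly larger open cross is a contractible Stein curve. By Siu's theorem \cite{Siu}, a Stein subvariety has arbitrarily small Stein neighborhoods. Take one inside an open set which deformation retracts onto this curve. On it the line bundles of the two branches are topologically trivial, hence trivial. Let $x$ and $y$ be equations of the branches contained in $D_{p-1}$ and $D_p$. On the second branch $x=\zeta_pe^{g}$. Extending $g$ by Cartan's Theorem B and replacing $x$ by $xe^{-g}$, we get $x=\zeta_p$ there. We do the same with $y$. The map $(x,y)$ is injective on the cross and is a local biholomorphism along it, so it is a chart satisfying the first point.

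The function $xy$ gives a frame of $\OO(-D)|_D$ over the cross. It equals a constant multiple of a flat frame times $e^{g_1(x)+g_2(y)}$, with $g_1(0)=g_2(0)=0$. We replace $(x,y)$ by $(xe^{-g_2(y)},ye^{-g_1(x)})$. This keeps the first point and makes $z_{p+1}/z_p$ equal to a constant $\lambda_p$ on $D_p$. The product of these constants is the monodromy or its inverse, which gives the third point.

Write $\Omega=h_p\frac{dy}y\wedge\frac{dx}x$. The residue of $\Omega$ along a component has simple poles at $0,\infty$ and no other pole, so it is a multiple of $d\zeta_p/\zeta_p$. Hence $h_p$ is constant on the cross. Comparing residues along $D_p$ shows that this constant does not depend on $p$, and we normalize it to be $1$. Then $h_p=1+\sum_{j,l\geq1}h_{jl}x^jy^l$. Replace $y$ by $ye^{H}$, where $H=\sum h_{jl}x^jy^l/l$. This gives the second point, and it preserves the other two because $H$ vanishes on the cross.\fin

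\section{Statement of the problem and results}

Let $Y$ be a locally anticanonical hypersurface whose normal bundle is unitary flat. The total space of $N$ is foliated by the hypersurfaces $z=\mathrm{const}$, and a thin neighborhood of $Y$ in $X$ is a small perturbation of this model. The problem is to decide whether the foliation persists with the same holonomy.

\begin{theo}\label{main}
Let $Y$ be a smooth compact K\"ahler hypersurface of a complex manifold of dimension $n+1\geq2$. If $Y$ is locally anticanonical and $c_1(N)=0$ in $H^2(Y,\R)$, then $\OO(Y)$ is flat near $Y$.
\end{theo}

\begin{theo}\label{cyc}
Let $D$ be a locally anticanonical cycle in a smooth complex surface. If its normal bundle is unitary flat, then $\OO(D)$ is flat near $D$.
\end{theo}

\begin{coro}\label{nine}
Let $X$ be a compact K\"ahler manifold of dimension at least $2$, with a smooth nonempty divisor $Y\in|-K_X|$ such that $c_1(N)=0$ in $H^2(Y,\R)$. Then every K\"ahler class of $X$ contains a metric with semipositive Ricci curvature, and $X\setminus Y$ is not Stein. This applies to the blow-up of $\PP^2$ at any nine points of a smooth cubic.
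\end{coro}

\begin{theo}\label{class}
A compact connected K\"ahler surface $X$ has a K\"ahler metric with semipositive Ricci curvature if and only if one of the following holds:
\begin{enumerate}
\item $c_1(X)=0$ in $H^2(X,\R)$.
\item $X=\PP(E)$, for a polystable bundle $E$ of rank two over an elliptic curve.
\item $X$ is rational and $-K_X$ is semiample.
\item $X$ is rational, $K_X^2=0$, and $|-K_X|$ contains either a smooth curve or a cycle with unitary flat normal bundle.
\end{enumerate}
\end{theo}

The new part of Theorem \ref{class} is that every surface of the fourth class has such a metric. We prove the other implications as well, for completeness.

\paragraph{Plan of the proof.} In Section \ref{iter} we write the leaves as graphs and solve their equation by repeated use of the operator $T$. This proves Theorem \ref{main}. In Section \ref{itercyc} the leaves are chains of annuli. We match these annuli up to a translation term, and a correction of their moduli makes this term vanish. This proves Theorem \ref{cyc}. In Section \ref{end} we pass from flat metrics to semipositive ones and obtain Corollary \ref{nine} and Theorem \ref{class}. Section \ref{para} contains the version with parameters.

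\section{An iterative process for a smooth hypersurface}\label{iter}

We keep the notation of Proposition \ref{nf}.

\subsection{The equation of the leaves}

For $r>0$ let $\mathcal A_r$ be the Banach space of series
\[
u=\sum_{j\geq1}u_j(y)w^j,\qquad \|u\|_r=\sum_{j\geq1}\|u_j\|r^j<\infty ,
\]
where $u_j$ is a section of $N^{-j}$ of Sobolev class $H^{2k}$. We use the same norm for series of forms. By Lemma \ref{norms} this norm is submultiplicative, and $u$ is a $C^2$ function on $\{|w|<r\}\subset N$, holomorphic in $w$.

We look for the leaves as the graphs of the maps $\sigma_w(y)=\big(y,we^{u(y,w)}\big)$. Put
\[
\mathcal B(u)=\sum_{j\geq1}\beta_jw^je^{ju},\qquad \gamma=u\,\Omega_Y+\mathcal B(u).
\]
By (\ref{div}), for every fixed $w\neq0$,
\begin{equation}\label{Psi}
\Psi:=\sigma_w^*\Phi^*\Omega=d_Yu\wedge\Omega_Y+d_Y\mathcal B(u)=d_Y\gamma .
\end{equation}
We want $\Psi=0$. We first solve the equation
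\begin{equation}\label{fix}
u\,\Omega_Y=-\mathcal B(u)^{n,0}-T\big(\mathcal B(u)^{n-1,1}\big),
\end{equation}
where $T$ acts on each coefficient of the series in $w$.

\subsection{Convergence of the method}

\begin{lema}\label{contr}
For $r$ small enough, equation (\ref{fix}) has a unique solution with $\|u\|_r\leq1$. Its coefficients $u_j$ are smooth.
\end{lema}

\Pf If $u,u'$ belong to the unit ball of $\mathcal A_r$ and $er<R$, then
\begin{eqnarray*}
\|\mathcal B(u)\|_r&\leq&C_1\sum_{j\geq1}(er/R)^j,\\
\|\mathcal B(u)-\mathcal B(u')\|_r&\leq&C_1\sum_{j\geq1}j\,(er/R)^j\,\|u-u'\|_r .
\end{eqnarray*}
By Lemma \ref{norms}, the operator $T$, the projections on types and the division by $\Omega_Y$ are bounded on $N^{-j}$-valued forms, uniformly in $j$. So they are bounded for $\|\cdot\|_r$, uniformly in $r$. For small $r$ the right hand side of (\ref{fix}), divided by $\Omega_Y$, is thus a contraction of the unit ball. Its iterates at $0$ converge geometrically to the solution.

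The coefficient of $w^j$ in $\mathcal B(u)$ is a polynomial in $u_1,\dots,u_{j-1}$ with smooth coefficients. Since $T$ preserves smoothness, the $u_j$ are smooth by induction.\fin

\subsection{Vanishing of the rest}

\begin{lema}\label{rest}
For the solution of (\ref{fix}) one has $\Psi=0$.
\end{lema}

\Pf Write $\gamma=\sum_{j\geq1}\gamma_jw^j$ and $\Psi=\sum_{j\geq1}\Psi_jw^j$, so that $\Psi_j=d\gamma_j$. The form $u\Omega_Y$ has type $(n,0)$, so equation (\ref{fix}) says that $\gamma_j^{n,0}=-T\gamma_j^{n-1,1}$ for all $j$.

Suppose that $\Psi_l=0$ for $l<j$. We claim that $\Psi_j$ has pure type $(n,1)$. This is a local statement. By (\ref{dec}),
\[
\Psi=\omega_0\wedge\omega_1\wedge\dots\wedge\omega_n,\qquad \omega_0=d_Y(u+\ell\circ\sigma_w),\quad \omega_i=d_Y(\xi_i\circ\sigma_w).
\]
These $1$-forms on $Y$ depend holomorphically on $w$, also at $w=0$. At $w=0$ the forms $\omega_1,\dots,\omega_n$ are a frame of the $(1,0)$-forms, with product $\Omega_Y$. Hence for small $w$ we can write $\omega_0$ as a combination of $\omega_1,\dots,\omega_n$ plus a $(0,1)$-form $\epsilon=\sum_{l\geq0}\epsilon_lw^l$. Then
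\[
\Psi=\epsilon\wedge\big(\Omega_Y+O(w)\big).
\]
The product with $\Omega_Y$ is injective on $(0,1)$-forms. So $\epsilon_l=0$ for $l<j$, and $\Psi_j=\epsilon_j\wedge\Omega_Y$. This proves the claim.

The second point of Proposition \ref{coh}, with $F=N^{-j}$, now gives $\Psi_j=0$. The lemma follows by induction.\fin

\subsection{The equations of $Y$}

Put $\Sigma(y,w)=\Phi\big(y,we^{u(y,w)}\big)$. This map has the same differential as $\Phi$ along the zero section. It is therefore a $C^2$ diffeomorphism from a neighborhood of the zero section onto a neighborhood of $Y$. Through $\Sigma^{-1}$, the coordinate $w$ becomes a local $C^2$ function on $X$. It vanishes exactly on $Y$, its differential does not vanish there, and it is well defined up to constants of modulus one.

Since $\Sigma$ is holomorphic in $w$, the form $\Sigma^*\Omega$ has no term in $d\bar w$. Its part without $dw$ is $\Psi$, which is zero. Hence $\Sigma^*\Omega$ is divisible by $dw$. On $X$ this means that, outside $Y$,
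\[
\db w\wedge\Omega=dw\wedge\Omega=0 .
\]
As $\Omega$ has type $(n+1,0)$ and no zero, $\db w=0$ outside $Y$, and then everywhere by continuity. The functions $w$ are thus holomorphic equations of $Y$ which differ by constants of modulus one. Theorem \ref{main} is proved.\fin

\section{An iterative process for a cycle}\label{itercyc}

We prove Theorem \ref{cyc}. A suitable neighborhood of $D$ retracts onto $D$, whose fundamental group is $\Z$. The hypotheses pass to its triple cover. A flat metric on the cover gives one downstairs, by taking the geometric mean over the deck group. So we may assume $q\geq3$ and use Proposition \ref{charts}.

Fix $R>0$ such that each chart contains $\{|x|,|y|\leq2,\ |xy|\leq R\}$, and such that (\ref{glue}) holds near $\{\frac12\leq|x|\leq2,\ |z|\leq R\}$. The coefficients of $x^lz^j$ in $A_p$ and $B_p$ are then bounded by $C_22^{-|l|}R^{-j}$, and they vanish for $j=0$. Since $|\lambda_1\cdots\lambda_q|=1$, we can choose radii with
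\[
r_{p+1}=|\lambda_p|\,r_p\qquad(p\in\Z/q\Z),
\]
whose maximum $r$ is as small as we wish. This is the only use of the unitarity of the monodromy.

\subsection{The unknowns}

Let $\mathcal W_p$ be the Banach algebra of series
\[
\phi=\sum_{j\geq1,\ l\in\Z}\phi_{jl}w^j\zeta^l,\qquad\|\phi\|=\sum|\phi_{jl}|\,r_p^j\,(1+|l|)<\infty .
\]
Let $\mathcal N_p$ be the space of series
\[
\phi(\zeta,\eta,w)=\phi^0(w)+\sum_{l\geq1}\phi^+_l(w)\zeta^l+\sum_{l\geq1}\phi_l^-(w)\eta^l=\phi^0+\phi^++\phi^-
\]
such that $\phi(\zeta,1/\zeta,w)\in\mathcal W_p$, with the norm of the latter. The unknowns are $u_p,v_p\in\mathcal N_p$ with $u_p^0=0$, and $\tau_p\in\mathcal W_p$ independent of $\zeta$. We give the set of all unknowns the maximum of their norms, and we put
\[
s_p=u_p+v_p,\qquad t_p=we^{\tau_p(w)} .
\]
The piece of leaf with parameter $w$ in the $p$-th chart will be the image of the annulus $\{\zeta\eta=t_p(w),\ |\zeta|,|\eta|\leq1\}$ under
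\begin{equation}\label{neck}
x_p=\zeta e^{u_p},\qquad y_p=\eta e^{v_p},\qquad\text{so that}\quad z_p=we^{\tau_p+s_p}.
\end{equation}
We want its boundary $|\zeta|=1$ to match the boundary $|\eta|=1$ of the piece with parameter $\lambda_pw$ in the next chart, through $\eta=1/\zeta$. For $\phi\in\mathcal N_p$ and $\psi\in\mathcal N_{p+1}$, the corresponding boundary values are
\[
\phi^{\rm out}=\phi\big(\zeta,t_p(w)/\zeta,w\big),\qquad\psi^{\rm in}=\psi\big(t_{p+1}(\lambda_pw)\zeta,1/\zeta,\lambda_pw\big).
\]
If $\|t_p\|,\|t_{p+1}\|\leq1$, they belong to $\mathcal W_p$ and have norms at most $\|\phi\|$ and $\|\psi\|$. Put $x=\zeta\exp(u_p^{\rm out})$ and $z=t_p\exp(s_p^{\rm out})$. We consider the system
\begin{eqnarray}
u_p^{\rm out}+v_{p+1}^{\rm in}-A_p(x,z)&=&0,\label{Ea}\\
\Pi\big(s_{p+1}^{\rm in}-s_p^{\rm out}-B_p(x,z)\big)&=&0,\label{Eb}\\
\tau_p+s_p^0+\sum_{l\geq1}l\,t_p^l\big(s^-_{p,l}u^+_{p,l}-s^+_{p,l}u^-_{p,l}\big)&=&0,\label{Ec}
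\end{eqnarray}
where $\Pi$ removes the terms independent of $\zeta$. Those terms carry the small divisors, and we make no attempt to solve for them. Instead we impose (\ref{Ec}), which corrects the modulus $t_p$. Expanding in $\zeta$, one checks that (\ref{Ec}) means
\begin{equation}\label{flux}
\oint_{|\zeta|=1}(\tau_p+s_p^{\rm out})\,\frac{dx}x=0 .
\end{equation}

\subsection{Convergence of the method}

\begin{lema}
For $r$ small enough, the system (\ref{Ea})--(\ref{Ec}) has a solution of norm at most $\frac14$.
\end{lema}

\Pf Remove from the left hand sides every term that contains a positive power of $t_p$ or $t_{p+1}$. This includes $A_p$ and $B_p$. What remains is the linear map with components
\[
u_p^+(\zeta,w)+\big(v^0_{p+1}+v^-_{p+1}\big)(1/\zeta,\lambda_pw),\qquad s^-_{p+1}(1/\zeta,\lambda_pw)-s_p^+(\zeta,w),\qquad\tau_p+v_p^0 .
\]
The substitution $w\mapsto\lambda_pw$ is an isometry for our radii. The first component determines $u^+,v^0,v^-$. The second determines $s^+,s^-$, hence $v^+$ and $u^-$. The third determines $\tau$. So this linear map is invertible, and the norm of its inverse is at most $2$.

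On the ball of radius $\frac12$ we have $\|t_p\|\leq e^{1/2}r$, and for $j\geq1$
\[
\|x^lz^j\|\leq(1+|l|)\,e^{|l|/2}\,\big(e^{3/2}r\big)^j .
\]
Since $e^{1/2}<2$, the series for $A_p(x,z)$ and $B_p(x,z)$ converge normally and have norm $O(r)$. The other removed terms are $u_p^-$ and $s_p^-$ at $\eta=t_p/\zeta$, the series $v_{p+1}^+$ and $s_{p+1}^+$ at $t_{p+1}\zeta$, and the sum in (\ref{Ec}). Each has norm at most a constant times $\max_p\|t_p\|$.

The removed terms thus form a holomorphic map of size $O(r)$ on the ball of radius $\frac12$. By the Cauchy estimate, its Lipschitz constant on the ball of radius $\frac14$ is $O(r)$. Solving the linear system repeatedly is then a contraction of that ball.\fin

\subsection{Vanishing of the translation term}

Fix $p$ and $0<|w|<r_p$, and drop the index $p$ from $A_p,B_p$. Let $\Gamma$ be the $C^1$ loop $\zeta\mapsto(x,z)$, $|\zeta|=1$. Put
\[
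I=\tau_p(w)+s_p^{\rm out},\qquad I'=\tau_{p+1}(\lambda_pw)+s^{\rm in}_{p+1}.
\]
Thus $z=we^I$ on $\Gamma$. The boundary of the next piece has coordinates $y'=\zeta^{-1}\exp(v_{p+1}^{\rm in})$ and $z'=\lambda_pwe^{I'}$. Equations (\ref{Ea}) and (\ref{Eb}) say that
\[
y'=x^{-1}e^{A(x,z)},\qquad I'=I+B(x,z)+c,
\]
where $c$ does not depend on $\zeta$. In view of (\ref{glue}), the two pieces match if $c=0$.

\begin{lema}
One has $c=0$.
\end{lema}

\Pf Consider the $1$-form
\[
\vartheta=B\,\frac{dx}x+A\,\frac{dz}z-B\,dA
\]
on $\{\frac12<|x|<2,\ |z|<R\}$. It is holomorphic and restricts to zero on $\{z=0\}$, because $A$ and $B$ vanish there. The second point of Proposition \ref{charts} gives
\[
\frac{dz}z\wedge\frac{dx}x=\Big(\frac{dz}z+dB\Big)\wedge\Big(\frac{dx}x-dA\Big),
\]
which is the equality $d\vartheta=0$. Since $\Gamma$ is homotopic to a loop in $\{z=0\}$, we get $\int_\Gamma\vartheta=0$.

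On the annulus of index $p+1$, the form $(\tau_{p+1}+s_{p+1})\,dx_{p+1}/x_{p+1}$ is holomorphic and continuous up to the boundary. By (\ref{flux}) and Cauchy's theorem, its integral vanishes on both boundary circles. On the circle $|\eta|=1$ we have $dx_{p+1}/x_{p+1}=dI'-dy'/y'$, so that $\oint I'\,dy'/y'=0$. We now use (\ref{flux}) for the index $p$, and integrate by parts with $dI=dz/z$:
\[
0=\oint(I+B+c)\Big(\frac{dx}x-dA\Big)=2\pi i\,c+\oint\Big(B\,\frac{dx}x+A\,dI-B\,dA\Big)=2\pi i\,c+\int_\Gamma\vartheta .
\]
Hence $c=0$.\fin

\subsection{The equations of $D$}

Choose $\delta\in(0,1)$ so that each $t_p$ is injective on $\{|w|<\delta r_p\}$. Let
\[
M_p=\big\{(\zeta,\eta,w)\ \big|\ |\zeta|,|\eta|\leq1,\ |w|<\delta r_p,\ \zeta\eta=t_p(w)\big\}.
\]
Glue $M_p$ to $M_{p+1}$ along $|\zeta|=1$ by $(\zeta,w)\sim(\eta,w')=(1/\zeta,\lambda_pw)$. We obtain a smooth complex surface $M$, with $(\zeta,w)$ as a chart across each seam. The curve $\{w=0\}$ is a copy of $D$. The functions $w/r_p$ are local equations of this curve, and they differ by constants of modulus one.

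Since the pieces match, the maps (\ref{neck}) define a continuous map $\Sigma$ from $M$ to the given surface. It is holomorphic off the seams, hence everywhere by Morera's theorem. As $u_p,v_p,\tau_p$ vanish for $w=0$, the map $\Sigma$ is the identity on $D$ and $z_p\circ\Sigma=w(1+O(w))$. It is therefore a local biholomorphism at the smooth points of $D$. At the nodes it is tangent to the identity by (\ref{neck}). So $\Sigma$ is a biholomorphism between neighborhoods of $D$, and Theorem \ref{cyc} is proved.\fin

\section{Semipositive metrics and the end of the proof}\label{end}

\subsection{From flat metrics to semipositive metrics}

The following gluing argument is the one used by Brunella \cite{Bru} and Koike \cite{Koi20}.

\begin{lema}\label{semi}
Let $L$ be a line bundle on a compact complex manifold $X$, and let $Z$ be the common zero set of sections $s_1,\dots,s_m$ of $L$. If $L$ is flat near $Z$, then $L$ is semipositive.
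\end{lema}

\Pf Let $h_0$ be a flat metric near the closure of a neighborhood $V$ of $Z$. The function $\psi=\log\sum|s_i|^2_{h_0}$ is plurisubharmonic, and $\psi>c$ on $\partial V$ for some real $c$. Take a smooth convex nondecreasing function $\chi$, constant near $-\infty$, with $\chi(t)=t$ for $t\geq c$. The metric $h_0e^{-\chi(\psi)}$ is smooth on $V$ and has semipositive curvature. Near $\partial V$ it equals the metric $|\cdot|^2/\sum|s_i|^2$, which is smooth and semipositive on $X\setminus Z$. The two metrics glue.\fin

\noindent\emph{Proof of Corollary \ref{nine}. } By Theorem \ref{main} and Lemma \ref{semi}, the bundle $-K_X=\OO(Y)$ is semipositive. By Yau's theorem \cite{Yau}, its curvature form is the Ricci form of a metric in any given K\"ahler class.

For small $\varepsilon>0$ the set $\{|w|=\varepsilon\}$ is compact in $X\setminus Y$ and is a union of complex hypersurfaces. By the maximum principle, no function is strictly plurisubharmonic near it. So $X\setminus Y$ is not Stein.

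Finally, if nine points of a smooth cubic are blown up, its strict transform is anticanonical and has self-intersection zero.\fin

\subsection{Rational surfaces with $K_X^2=0$}

Let $X$ be a rational surface with $-K_X$ nef and $K_X^2=0$. By the Riemann--Roch theorem there is a divisor $D\in|-K_X|$. It is connected because $h^1(K_X)=0$, and it has zero intersection with each of its components. It is not a multiple of another divisor, because $X$ contains a $(-1)$-curve.

Such a divisor has the type of a non-multiple fiber in Kodaira's list (see \cite{Sak} and \cite[V.7]{BHPV}). Thus $D$ is a smooth elliptic curve, or a cycle, or a curve whose support is simply connected. In all cases the intersection matrix of its components has corank one.

The next lemma follows the ideas of \cite{Bru,Koi17,Koi19}.

\begin{lema}\label{nec}
Suppose that $-K_X$ is semipositive. If $D$ is a cycle, then its normal bundle is unitary flat. If the support of $D$ is simply connected, then $-K_X$ is semiample.
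\end{lema}

\Pf Let $h$ be a metric on $\OO(D)$ with curvature $\theta\geq0$. The integral of $\theta$ on each component of $D$ is zero, so $h$ is flat on each component. For a cycle, the continuity of $h$ at the nodes shows that the monodromy has modulus one.

Suppose now that the support of $D$ is simply connected. Let $s$ be the canonical section and $\varphi=-\log|s|^2_h$, so that $dd^c\varphi=\theta$ outside $D$. Locally $\varphi+\log|f|^2$ is smooth, where $f$ is an equation of $D$. By the \L{}ojasiewicz gradient inequality, $|df|/|f|$ tends to infinity at $D$. Hence all large values $c$ of $\varphi$ are regular.

The compact sets $V_c=\{\varphi\geq c\}\cup D$, for $c$ large, deformation retract onto one another and form a basis of neighborhoods of $D$. So they have the cohomology of $D$. Let $S=\partial V_c$. In the exact sequence with rational coefficients
\[
H_2(V_c)\longrightarrow H_2(V_c,S)\longrightarrow H_1(S)\longrightarrow H_1(V_c)=0,
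\]
the first map is the intersection matrix. Therefore $b_1(S)=1$.

We have $\theta^2=0$, since $\theta^2\geq0$ and $D^2=0$. Stokes' formula on $\{\varphi\leq c\}$ gives $\int_Sd^c\varphi\wedge\theta=0$, and the integrand is nonnegative. So $\theta$ vanishes on the complex tangent lines of $S$. As $\theta\geq0$, these lines lie in its kernel, and thus $\theta|_S=0$.

Consequently $d^c\varphi|_S$ is a closed $1$-form without zeros, whose kernel is the complex tangent line. Since $b_1(S)=1$, its periods form a cyclic group, and it defines a fibration over a circle. The fibers are compact complex curves disjoint from $D$. Take two disjoint homologous ones $C,C'$. They are linearly equivalent because $X$ is rational, so $|C|$ has no base point. From $C^2=C\cdot D=D^2=0$ and the Hodge index theorem, $C$ and $D$ are proportional in $\mathrm{Pic}(X)$. Hence $D$ is semiample.\fin

\subsection{Proof of Theorem \ref{class}}

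We first show that the listed surfaces have the required metric. In the first and third cases this follows from Yau's theorem. In the second case $E$ is projectively unitary flat, so $X$ is a quotient of $\C\times\PP^1$ by isometries of a product of a flat metric and a round one. In the fourth case we apply Theorem \ref{main} or Theorem \ref{cyc}, then Lemma \ref{semi} and Yau's theorem.

Conversely, suppose that $-K_X$ is semipositive. If a positive multiple of $K_X$ is effective, its degree for a K\"ahler class is nonpositive, so it is trivial and $c_1(X)=0$. Otherwise, by the Enriques--Kodaira classification \cite{BHPV}, $X$ is birationally ruled over a curve of some genus $g$. If $g\geq1$, then $0\leq K_X^2\leq8(1-g)$. This forces $g=1$ and $X=\PP(E)$.

In that case $E$ is semistable, since a section $C$ with $C^2<0$ would have $-K_X\cdot C<0$. If $E$ is not polystable, then up to a twist it is the nonsplit extension of $\OO$ by $\OO$. For this bundle $-K_X$ has no smooth semipositive metric \cite[Example 1.7]{DPS94}. So we are in the second case.

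If $g=0$, then $X$ is rational. When $K_X^2>0$, the bundle $-K_X$ is nef and big, hence semiample by the base point free theorem. When $K_X^2=0$, Lemma \ref{nec} places $X$ in the third or the fourth case.\fin

\section{A parametrized version and the blow-up of $\PP^3$ at eight points}\label{para}

The solution of (\ref{fix}) is a uniform limit of iterates, so it depends holomorphically on the form $\beta$. We use this to treat a base locus of higher codimension. Results of this kind were obtained by Koike \cite{Koi20} under a diophantine condition.

\begin{theo}\label{pencil}
Let $X$ be a compact complex manifold of dimension $m+1\geq2$, and let $L$ be a line bundle with $mL=-K_X$. Suppose that $m$ sections of $L$ vanish transversally along a smooth connected curve $C$, which is their common zero set, and that $\deg L|_C=0$. Then $L$ is flat near $C$ and semipositive on $X$.
\end{theo}

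For example, let $Z$ be a projective manifold of dimension $m+1$ with $-K_Z=mH$ and $H$ ample. Let $C$ be a smooth transversal intersection of $m$ members of $|H|$, and blow up any $H^{m+1}$ distinct points of $C$. The theorem applies with $L=H-\sum E_i$, where the $E_i$ are the exceptional divisors. For $Z=\PP^3$ and $H=\OO(2)$ we find that \emph{the blow-up of $\PP^3$ at any eight distinct points of a smooth elliptic quartic curve has a K\"ahler metric with semipositive Ricci curvature}.\medskip

\Pf By Theorem \ref{main} and Lemma \ref{semi} we may assume $m\geq2$, and it is enough to prove flatness. Let $s=(s_1,\dots,s_m)$ be the sections and $N=L|_C$. The differential of $s$ identifies the normal bundle of $C$ with $N^{\oplus m}$. We write its points as $(y,z)$, with $z\in\C^m$ in a flat frame of $N$.

Take $\Phi$ as in Lemma \ref{discs}. A partition of unity on $C$ gives a smooth isomorphism from $\Phi^*L$ to the pull-back of $N$, which is holomorphic on the fibers and is the identity over $C$. Through it, $s\circ\Phi=z+O(|z|^2)$, and this map is holomorphic in $z$. Composing $\Phi$ with its fiberwise inverse, we may assume that $s\circ\Phi=z$. In a holomorphic frame of $L$ this reads
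\begin{equation}\label{sz}
s\circ\Phi=g(y,z)\,z,
\end{equation}
where $g$ is a smooth scalar function without zeros, holomorphic in $z$.

For $v\in\C^m\setminus\{0\}$ let $S_v$ be the surface on which $s$ is proportional to $v$. It is smooth near $C$, and $(y,\zeta)\mapsto\Phi(y,\zeta v)$ is a family of discs for $C\subset S_v$ as in Lemma \ref{discs}. Let $\tilde X$ be the blow-up of $C$, with exceptional divisor $E$. The $S_v$ are the fibers of the map $\pi:\tilde X\to\PP^{m-1}$ defined by $s$, which is a submersion near $E$. Since $\pi^*\OO(1)=L-E$, its relative canonical bundle is
\[
-mL+(m-1)E+m(L-E)=-E .
\]
So near $C$ the surfaces $S_v$ carry $2$-forms with divisor $-C$, depending holomorphically on $[v]$. Their residue on $C$ does not depend on $[v]$, by compactness of $\PP^{m-1}$.

By (\ref{sz}), the map $(y,\zeta,v)\mapsto\Phi(y,\zeta v)$ lifts to a smooth map into $\tilde X$, holomorphic in $(\zeta,v)$. Hence the coefficients $\beta_j^v$ given by Proposition \ref{nf} are holomorphic in $v$. They satisfy $\beta_j^{av}=a^j\beta_j^v$ for $a\in\C^*$, and the constants $C_1,R$ are uniform for $\frac12\leq|v|\leq2$.

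Lemma \ref{contr} therefore applies with a single radius $r$. The coefficients of all the iterates, and so the coefficients $u_j^v$ of their limit, are holomorphic in $v$ and homogeneous of degree $j$. By Hartogs' theorem they are homogeneous polynomials in $v$, and $\|u_j^v\|\leq r^{-j}$ for $|v|=1$. Thus
\[
U(y,w)=\sum_{j\geq1}u_j^w(y)
\]
is a $C^2$ function on $\{|w|<r\}\subset N^{\oplus m}$, holomorphic in $w$.

The map $\Sigma(y,w)=\Phi\big(y,we^{U(y,w)}\big)$ is a diffeomorphism near the zero section. Its inverse gives local functions $w=(w_1,\dots,w_m)$ on $X$, well defined up to a common constant of modulus one. By Section \ref{iter} they are holomorphic along each surface $S_v$. They are also holomorphic along the transversal balls $\Sigma(y,\cdot)$. The tangent spaces of these two families of complex submanifolds span that of $X$, so $w$ is holomorphic.

By (\ref{sz}) we have $s=w\,e$ for a continuous local frame $e$ of $L$. This frame is holomorphic outside $C$, hence everywhere, and it is well defined up to constants of modulus one. So $L$ is flat near $C$.\fin

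\end{document}
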